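\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cx{{\mathbb C}}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\del{\overline\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\ls{\lesssim}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1 :}}

\begin{document}

\title{\bf Existence of Pseudo-Holomorphic Curves on Almost K\"ahler Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Closed anti-invariant 2-forms obstruct the existence of pseudo-holomorphic curves. We show that in high degree there is no other obstruction, for every almost complex structure compatible with an integral symplectic form on a closed 4-manifold. Thus Donaldson's symplectic surfaces can be made exactly holomorphic for the given structure, and the Lefschetz theorem on $(1,1)$ classes holds without integrability. On K\"ahler surfaces with $p_g>0$, the required degree cannot be bounded independently of the structure.
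\end{abstract}

\bigskip

Let $(X,\omega)$ be a closed connected symplectic 4-manifold with a compatible almost complex structure $J$. A real 2-form $\alpha$ is {\em anti-invariant} if $\alpha(J\cdot,J\cdot)=-\alpha$. The closed anti-invariant forms make up a finite dimensional space $\cH_J$. For integrable $J$ they are the real parts of the holomorphic 2-forms. They vanish on complex lines, so every $J$-holomorphic curve $C$ satisfies
\begin{equation}\label{necessary}
\int_C\alpha\,=\,0\qquad\mbox{for all }\alpha\in\cH_J.
\end{equation}
On K\"ahler surfaces, Lee \cite{L1} used $\alpha$ to tilt $J$ into a new structure $J_\alpha$. On a $J_\alpha$-complex line, $\alpha$ equals $|\alpha|^2$ times a positive area form. Integration then gives {\em image localization}\,:
\begin{itemize}
\item {\em a $J_\alpha$-holomorphic curve whose class pairs to zero with $\alpha$ is contained in the zero set of $\alpha$.}
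\end{itemize}
This is the basis of the local Gromov-Witten theory of spin curves in \cite{LP} and \cite{L2}, where it serves to remove curves. Here we use the same identity to produce them.

Suppose $[\omega]$ is integral. If $J$ is integrable, the theorems of Kodaira and Lefschetz give many curves and show that (\ref{necessary}) is the only condition on the group generated by their classes. For general $J$, Donaldson \cite{D} and Auroux \cite{A1} constructed symplectic surfaces of every large degree. These surfaces are holomorphic only for a perturbation of $J$ that changes with the degree. This leaves the following problem\,:
\begin{itemize}
\item {\em can Donaldson's surfaces be made holomorphic for $J$ itself\,? In particular, does a closed $J$-holomorphic curve pass through every point of $X$\,?}
\end{itemize}
When $b^+=1$, curves through every point are supplied by non-zero invariants (\cite{G}, \cite{T1}, \cite{LL}; see also \cite{T2}). They are embedded for generic $J$. When $b^+>1$, Taubes' invariants with point constraints vanish, and his theory gives curves only in finitely many classes. On tori it gives none. Bangert \cite{Ba} found entire curves in all tame almost complex tori, but these need not close up. To our knowledge, the existence of a single closed curve was unknown for a general $J$ compatible with the standard form on $T^4$.

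\medskip
We solve this problem for all $X$ and $J$. In Section~\ref{S:A} we prove\,:

\begin{thmA}
Suppose $[\omega]$ is the image of a class $e\in H^2(X;\Z)$, and let $J$ be any $\omega$-compatible almost complex structure. For $A\in H^2(X;\Z)$ and points $x_1,\dots,x_m\in X$, the following are equivalent\,:
\begin{itemize}
\item[(a)] $A\cdot[\alpha]=0$ for all $\alpha\in\cH_J$.
\item[(b)] For every sufficiently large $k$, there is a connected embedded $J$-holomorphic curve $C_k$ that passes through $x_1,\dots,x_m$ and is Poincar\'e dual to $A+ke$.
\end{itemize}
The curves in (b) can be chosen so that $\frac1k[C_k]\to\omega$ as currents.
\end{thmA}

Condition (a) always holds for $A=0$. Writing $A=(A+ke)-ke$, we also obtain the Lefschetz theorem\,: an integral class is a difference of $J$-holomorphic curves if and only if it is orthogonal to $\cH_J$. Neither integrality nor compatibility can simply be dropped. A very general complex torus has no curves, and such a torus can be tamed by the standard integral form. The hypotheses can, however, often be arranged by changing $\omega$.

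\begin{cor}
Suppose $J$ is compatible with some symplectic form and $\cH_J$ is spanned by forms with rational periods. Then embedded $J$-holomorphic curves pass through every finite set, and their classes generate the group of integral classes orthogonal to $\cH_J$. Every $J$-compatible symplectic form is a weak limit of positive multiples of such curves.
\end{cor}

We have $\cH_J=0$ whenever $b^+=1$. In general, $\cH_J=0$ for an open dense set of almost complex structures \cite{TWZZ}. According to the recent preprint \cite{O}, every tamed $J$ on a closed 4-manifold is compatible with some symplectic form. Granting that result, which we use nowhere else, the Corollary applies to an open dense set of tamed structures on every closed symplectic 4-manifold.

Our method is to correct Donaldson's surfaces by a small normal displacement. The linearized equation may fail to be surjective. As in Lee's family equation \cite{L1}, we therefore add an unknown form $v\in\cH_J$ to the equation. We solve the enlarged problem, and image localization then forces $v=0$. In the integrable case this corresponds to the semiregularity of ample divisors (cf.\ \cite{Bl}). The main work lies in estimates that are uniform as $k\to\infty$. They rest on two new facts. The inclusion of a Donaldson surface in $X$ is uniformly bi-Lipschitz (Proposition~\ref{bilip}). Its failure to be holomorphic, which is of size $k^{-1/2}$ pointwise, is only of size $k^{-1}$ in a weak norm (Lemma~\ref{error}).

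\medskip
The lower bound on $k$ in Theorem~A must depend on $J$. A cut-off version of $J_\alpha$ gives the following, proved in Section~\ref{S:B}\,:

\begin{thmB}
Let $(X,\omega)$ be a compact K\"ahler surface with $p_g>0$. For every $R>0$ there are an $\omega$-compatible $J$ and a point of $X$ that lies on no non-constant $J$-holomorphic curve of area at most $R$.
\end{thmB}

Hutchings' alternative ECH capacities \cite{H} are the suprema, over compatible $J$ and finite sets of a given size, of the least area of a curve through the set. Theorem~B says that they are infinite for these surfaces. Beiner \cite[Remark 3.17]{Be} observed that $J_\alpha$ itself cannot show this, since it is not compatible with $\omega$.

\section{Anti-Invariant Forms}\label{S:forms}

This section collects the algebra used below. Let $g=\omega(\cdot,J\cdot)$ and let $\Lambda$ be the rank two bundle of anti-invariant forms. The bundle of self-dual forms is $\R\omega\oplus\Lambda$, and we normalize its metric by $|\omega|=1$. In particular, $\cH_J$ consists of harmonic forms. We give $\Lambda$ the orthogonal complex structure $I\phi=\phi(\cdot,J\cdot)$ and the unitary connection $\nabla$ obtained by projecting the Levi-Civita connection. We fix a finite collection of local unitary frames of $\Lambda$ covering $X$.

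The following facts are checked in a unitary basis.
\begin{itemize}
\item A 2-plane is $J$-invariant if and only if all elements of $\Lambda$ vanish on it.
\item The wedge product of an invariant and an anti-invariant 2-form is zero. Hence $[\omega]\cdot[\alpha]=0$ for $\alpha\in\cH_J$.
\item For a unit vector $e_1$, the map $\phi\mapsto\phi(\cdot,e_1)$ is an isometry from $\Lambda$ onto the covectors that vanish on $e_1$ and $Je_1$.
\end{itemize}

\begin{lemma}\label{algebra}
\begin{itemize}
\item[]
\item[(a)] There is a first order differential operator $D$ such that
$$\int_X (df\circ J)\wedge d\Phi\,=\,\int_X f\,D\Phi$$
for all $f\in W^{1,1}(X)$ and all smooth sections $\Phi$ of $\Lambda$.
\item[(b)] Let $Y$ be a vector field, and let $R_Y\Phi$ be the invariant part of the Lie derivative ${\mathcal L}_Y\Phi$. Then $R_Y$ is a bundle map on $\Lambda$, and
$$\int_X\omega\wedge R_Y\Phi\,=\,-\int_X d(\iota_Y\omega)\wedge\Phi.$$
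\end{itemize}
\end{lemma}

\begin{proof}
In (a) we may take $f$ smooth. The left side is $\int d(df\circ J)\wedge\Phi$, which involves only the anti-invariant part of $d(df\circ J)$. The terms containing second derivatives of $f$ form an invariant 2-form. So this part is linear in $df$, and one integration by parts gives (a).

For (b), note that ${\mathcal L}_Y(f\Phi)-f{\mathcal L}_Y\Phi=(Yf)\Phi$ is anti-invariant. Moreover $\omega\wedge R_Y\Phi=\omega\wedge{\mathcal L}_Y\Phi=-{\mathcal L}_Y\omega\wedge\Phi$, because $\omega\wedge\Phi=0$.
\end{proof}

\section{Donaldson Surfaces}\label{S:Donaldson}

Choose Hermitian line bundles $L$ and $L_A$ with Chern classes $e$ and $A$. Give them unitary connections of curvature $-2\pi i\,\omega$ and $-2\pi i\,\kappa$. Throughout,
$$h\,=\,k^{-1/2}.$$
Given constants $b_0,b_1,\dots$ and $\eta>0$, call a section $s$ of $L_A\otimes L^k$ {\em admissible} if, everywhere on $X$,
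\begin{equation}\label{admissible}
|\nabla^js|+|\nabla^j\del s|\,\le\, b_j\,h^{-j}\quad(j\geq0),\qquad\quad |s|+h|\nabla s|\,\geq\,\eta.
\end{equation}
The norms are taken with respect to $g$.

\begin{theorem}[\cite{D}, \cite{A1}]\label{DA}
There are constants $b_j$ and $\eta$ for which admissible sections exist for all large $k$.
\end{theorem}

For the version with derivatives of all orders, see \cite{A2}. Until the end of Section~\ref{S:A}, $k$ is large, $s$ is admissible and $C=s^{-1}(0)$. We write $a\ls b$, or $a=O(b)$, for bounds whose constants depend only on $(X,\omega,J)$, the two line bundles and the constants in (\ref{admissible}). The symbol $c$ denotes a small positive constant of the same kind. Balls in $X$ are denoted by $B_X(x,r)$, and balls for the intrinsic distance $d_C$ by $B(y,r)$.

The implicit function theorem in the metric $h^{-2}g$ gives the following.
\begin{itemize}
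\item $C$ is a symplectic surface dual to $A+ke$. Within distance $ch$ of each of its points, it is the graph over the tangent plane of a function with $j$-th derivatives $O(h^{1-j})$. It has a tubular neighborhood of radius $ch$.
\item Along $C$, the plane $TC=\ker\nabla s$ differs from the complex line $\ker\partial s$ by $O(h)$. The $j$-th derivatives of the difference are $O(h^{1-j})$.
\item On all of $X$ we have
\begin{equation}\label{lower}
|s|\,\geq\, c\,\min\big(1,\ {\rm dist}(\cdot,C)/h\big).
\end{equation}
\end{itemize}

\begin{prop}\label{bilip}
We have ${\rm dist}(x,C)\ls h$ for all $x\in X$, and $d_C(y,y')\ls d_X(y,y')$ for all $y,y'\in C$. In particular, $C$ is connected.
\end{prop}

\begin{proof}
Take any sequence of admissible sections with $k\to\infty$ and any sequence of base points. Use normal coordinates scaled by $1/h$, and a radial gauge. A subsequence converges smoothly on compact sets to a section $f(z)e^{-\pi|z|^2/2}$ over $\cx^2$, with $f$ entire. The zero sets converge smoothly on compact sets to $Z=f^{-1}(0)$. The limit has the same uniform local structure as $C$, and
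\begin{equation}\label{growth}
\min\big(1,{\rm dist}(z,Z)\big)\,e^{\pi|z|^2/2}\ \ls\ |f(z)|\ \ls\ e^{\pi|z|^2/2}.
\end{equation}
If $Z$ were empty, $1/f$ would be an entire function tending to zero at infinity. So $Z\neq\emptyset$.

We claim that $Z$ is connected. Suppose $Z=Z_1\sqcup Z_2$ with $Z_1,Z_2$ closed and non-empty. The local graph property gives ${\rm dist}(Z_1,Z_2)\geq c$. So there is a function $\chi$ with bounded derivatives that equals $1$ on a uniform neighborhood of $Z_1$ and $0$ on a uniform neighborhood of $Z_2$. The form $\beta=\del\chi/f=\sum\beta_j\,d\bar z_j$ is smooth and $\del$-closed. By (\ref{growth}) it satisfies $|\beta|\ls e^{-\pi|z|^2/2}$, and its derivatives decay rapidly.

As in the standard proof of Hartogs' theorem, for each unit vector $a\in\cx^2$ the Cauchy transform
$$t_a(z)\,=\,\frac1\pi\int_{\cx}\frac{\sum_j\bar a_j\,\beta_j(z-\zeta a)}{\zeta}\,dA(\zeta)$$
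solves $\del t_a=\beta$. It tends to zero at infinity. By Liouville's theorem, $t=t_a$ is independent of $a$. Given $z$, choose $a$ orthogonal to $z$. Then $|z-\zeta a|^2=|z|^2+|\zeta|^2$, so $|t(z)|\ls e^{-\pi|z|^2/2}$. Thus $\chi-ft$ is a bounded entire function equal to $1$ on $Z_1$ and to $0$ on $Z_2$. This contradiction proves the claim.

The first assertion now follows by compactness, since every limit $Z$ is non-empty. Since every limit is connected, compactness also gives, for each $\rho$, a constant $\rho'$ such that $d_X(y,y')\le\rho h$ implies $d_C(y,y')\le\rho' h$. This and the local graph property prove the second assertion for $d_X(y,y')\ls h$. For more distant points, cut a minimizing geodesic of $X$ into pieces of length about $h$, and replace each endpoint by a point of $C$ within distance $O(h)$.
\end{proof}

For a section $\Phi$ of $\Lambda$, set
$$\Phi^\#(x)\,=\,\sup_{B_X(x,h)}\big(|\Phi|+|\nabla\Phi|\big).$$

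\begin{lemma}\label{periods}
\begin{itemize}
\item[]
\item[(a)] For every smooth 2-form $\psi$, we have $\big|\,h^2\int_C\psi-\int_X\omega\wedge\psi\,\big|\ls h\,\|\psi\|_{C^1}$.
\item[(b)] For every smooth section $\Phi$ of $\Lambda$, we have $\big|\int_C\Phi\,\big|\ls\int_X\Phi^\#$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\nabla s=(d\ell+i\vartheta)s$ off $C$, where $\ell=\log|s|$. By (\ref{lower}), the averages of $|\ell|$ and $1/|s|$ over all balls $B_X(x,h)$ are $O(1)$. In particular $\|\vartheta\|_{L^1}\ls h^{-1}$. The Poincar\'e-Lelong formula reads
\begin{equation}\label{PL}
\int_C\psi\,=\,\int_X(k\omega+\kappa)\wedge\psi\,+\,\frac1{2\pi}\int_X\vartheta\wedge d\psi.
\end{equation}
This proves (a), which is due to Donaldson.

For (b), take $\psi=\Phi$. Then $\omega\wedge\Phi=0$, and
$$\vartheta\,=\,-d\ell\circ J+2\,{\rm Im}(\del s/s).$$
By Lemma~\ref{algebra}\,(a) and the bound $|\del s|\ls1$,
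$$\Big|\int_C\Phi\,\Big|\ \ls\ \int_X\Big(1+|\ell|+\frac1{|s|}\Big)\big(|\Phi|+|\nabla\Phi|\big).$$
Averaging the first factor over balls of radius $h$ gives (b).
\end{proof}

\section{Analysis on Donaldson Surfaces}\label{S:analysis}

This section shows that, at scales above $h$, the surface $C$ behaves like the 4-manifold $X$. The argument is a form of the invariance of Poincar\'e inequalities under rough isometries \cite{CS}.

Let $\mu$ be $h^2$ times the area measure of $C$. We write $\|\cdot\|$ for the norm of $L^2(\mu)$ and set $\|\phi\|_1^2=\|\phi\|^2+\|\nabla\phi\|^2$. Proposition~\ref{bilip} and the local graph property give
\begin{equation}\label{volume}
r^2\max(r,h)^2\ \ls\ \mu\big(B(y,r)\big)\ \ls\ r^2\max(r,h)^2\qquad(0<r\le{\rm diam}\,C\ls1).
\end{equation}
By Lemma~\ref{periods}\,(a), $\mu$ converges weakly to $\omega^2$. Since $\cH_J$ is finite dimensional, it follows that
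\begin{equation}\label{Hnorm}
\|v\|_{C^1(X)}\ \ls\ \|v|_C\|\qquad\mbox{for }v\in\cH_J.
\end{equation}
For a section $\phi$ of $\Lambda|_C$ and a constant $\lambda$, define a function $m_\phi$ on $X$ by
$$m_\phi(x)^2\,=\,h^{-4}\int_{C\cap B_X(x,\lambda h)}\big(|\nabla\phi|^2+|\phi|^2\big)\,d\mu.$$
By Fubini's theorem, $\|m_\phi\|_{L^2(X)}\ls\|\phi\|_1$ when $\lambda\ls 1$.

\begin{lemma}\label{extension}
There are $\lambda\ls1$ and a linear map $\cE$ from sections of $\Lambda|_C$ to smooth sections of $\Lambda$ such that, for all $x\in X$,
$$(\cE\phi)^\#(x)\,\ls\, m_\phi(x),\qquad\quad h^{-4}\int_{C\cap B_X(x,h)}|\phi-\cE\phi|^2\,d\mu\ \ls\ h^2\,m_\phi(x)^2.$$
For real functions $u$ there is a similar map. The corresponding bounds for $d\,\cE u$ and $u-\cE u$ hold with only $|du|^2$ in the definition of $m_u$.
\end{lemma}

\begin{proof}
Let $\{y_j\}$ be a maximal $h$-separated subset of $C$. By Proposition~\ref{bilip}, there is a partition of unity $\{\chi_j\}$ on $X$ with bounded overlap, with $|d\chi_j|\ls 1/h$, and with $\chi_j$ supported within distance $O(h)$ of $y_j$. Work in one of the fixed frames near $y_j$, and let $\phi_j$ be the constant section equal to the average of $\phi$ over $B(y_j,h)$. Set $\cE\phi=\sum\chi_j\phi_j$.

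Fix $x$, and consider the indices $j$ for which the support of $\chi_j$ meets $B_X(x,h)$. By Proposition~\ref{bilip}, the balls $B(y_j,h)$ and the set $C\cap B_X(x,h)$ all lie in one intrinsic ball $B$ of radius $O(h)$. After rescaling, $B$ is a ball of bounded radius in a surface of bounded geometry, so it satisfies a uniform Poincar\'e inequality. For suitable $\lambda$ this gives
$$h^{-4}\int_B|\phi-\phi_j|^2\,d\mu\,\ls\, h^2m_\phi(x)^2,\qquad |\phi_j|+|\nabla\phi_j|\,\ls\, m_\phi(x).$$
Hence $|\phi_i-\phi_j|\ls h\,m_\phi(x)$ on $B_X(x,h)$ for any two such indices. Both estimates follow, since
$$\nabla\cE\phi\,=\,\sum_j d\chi_j\,(\phi_j-\phi_i)+\sum_j\chi_j\nabla\phi_j.$$
For functions there are no frames and $d\phi_j=0$, so the zeroth order terms do not occur.
\end{proof}

Integrating over $x$ gives $\|\cE\phi\|_{W^{1,2}(X)}\ls\|\phi\|_1$. Also, $\cE\phi$ varies by $O(h\,m_\phi(x))$ on $B_X(x,h)$, and this ball has $\mu$-measure $O(h^4)$. So for every smooth section $\Psi$ of $\Lambda$,
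\begin{equation}\label{trace}
\|\phi-\Psi|_C\|\ \ls\ \|\cE\phi-\Psi\|_{L^2(X)}+h\|\phi\|_1+h\|\Psi\|_{C^1}.
\end{equation}

\begin{lemma}\label{harmonic}
There are $r_1\geq c$ and $\gamma_0\in[c,1]$ such that the following hold on all intrinsic balls $B_r=B(y,r)$ with $r\le r_1$.
\begin{itemize}
\item[(a)] $\|u-\bar u\|_{L^2(B_r)}\ls r\|du\|_{L^2(B_r)}$, where $\bar u$ is the mean of $u$ over $B_r$.
\item[(b)] $\|u\|\ls r\|du\|$ if $u$ is supported in $B_r$.
\item[(c)] If $u$ is harmonic on $B_r$ and $h\le\theta r\le r/4$, then
$$\int_{B_{\theta r}}|du|^2\,d\mu\ \ls\ \theta^{\,2+2\gamma_0}\int_{B_r}|du|^2\,d\mu.$$
\end{itemize}
\end{lemma}

\begin{proof}
We first prove (a) with a ball of radius $O(r)$ on the right side. For $r\le h$ this follows from bounded geometry. For $r\geq h$, apply the Poincar\'e inequality of $X$ to $\cE u$. Then return to $C$ by Lemma~\ref{extension}, as in (\ref{trace}), and compare balls by Proposition~\ref{bilip}.

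By (\ref{volume}), $\mu$ is uniformly doubling. We use the following standard consequence of doubling and this weak Poincar\'e inequality (\cite[Sections 5.3 and 5.4]{SC}). The inequality holds with the same ball on both sides, and every harmonic function on $B_r$ satisfies
$$\mathop{\rm osc}_{B_{2\theta r}}u\ \le\ c^{-1}\theta^{\gamma_0}\,\mu(B_r)^{-1/2}\,\|u-\bar u\|_{L^2(B_r)}\qquad(\theta\le1/4).$$
The constants depend only on the doubling and Poincar\'e constants. This gives (a). Combining it with Caccioppoli's inequality and (\ref{volume}) gives (c). For (b), apply (a) on a concentric ball of radius $O(r)$ and measure at least $2\mu(B_r)$.
\end{proof}

From now on we fix $\gamma=\gamma_0/2$.

\section{The Cauchy-Riemann Equation}\label{S:equation}

This section writes the equation for a holomorphic graph over $C$ in a form adapted to Lemma~\ref{periods}. Let $N$ be the normal bundle of $C$. For a $C^1$ section $\xi$ of $N$, put
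$$\delta(\xi)\,=\,\sup\big(|\xi|/h+|\nabla\xi|\big).$$
If $\delta(\xi)\le c$, then $f_\xi=\exp\xi$ is an embedding of $C$ in $X$.

Extend a section $\phi$ of $\Lambda|_C$ to a 2-form $\tilde\phi$ on the tubular neighborhood by parallel transport along normal geodesics. Let $e_1,e_2$ be a local oriented orthonormal frame of $TC$. Define a section $F(\xi)$ of $\Lambda|_C$ by
\begin{equation}\label{defF}
\la F(\xi),\phi\ra\,=\,(f_\xi^*\tilde\phi)(e_1,e_2)\qquad\mbox{for all }\phi.
\end{equation}
Then $F(\xi)=0$ if and only if the tangent planes of $f_\xi(C)$ are $J$-invariant.

By Stokes' theorem, the derivative of $F$ at $\xi$ satisfies
\begin{equation}\label{defP}
\int_C\la dF_\xi(\zeta),\phi\ra\,d\mu\,=\,\int_C d\tilde\phi\big(\dot f,\,df_\xi e_1,\,df_\xi e_2\big)\,d\mu\,=\,\int_C\la\zeta,P_\xi\phi\ra\,d\mu.
\end{equation}
Here $\dot f=\frac{d}{dt}f_{\xi+t\zeta}|_{t=0}$, and the pointwise equality of the last two integrands defines a first order operator $P_\xi$. Set $P=P_0$, so that $dF_0=P^*$.

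\begin{lemma}\label{operator}
\begin{itemize}
\item[]
\item[(a)] $|(P_\xi-P)\phi|\ls\delta(\xi)\,(|\nabla\phi|+|\phi|)$ pointwise.
\item[(b)] $P$ is uniformly elliptic. Suppose $\phi$ is supported in the domain of one of the fixed frames, and regard $u$ and $\phi$ there as complex functions. Then
$$\Big|\int\la Pu,P\phi\ra\,d\mu-\int\la du,d\phi\ra\,d\mu\,\Big|\ \ls\ \int\big(h|du||d\phi|+|u||d\phi|+|du||\phi|+|u||\phi|\big)\,d\mu.$$
\item[(c)] $\|\phi\|_1\ls\|P\phi\|+\|\phi\|$ for all $\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
The form $d\tilde\phi$ is the alternation of $\nabla\tilde\phi$ plus a fixed smooth tensor on $X$ applied to $\tilde\phi$. Let $\pi$ be the projection of the tubular neighborhood onto $C$. Identify fibers by parallel transport along normal geodesics. The curvature of $\Lambda$ is bounded, so at the point $f_\xi(y)$ we have
$$\nabla\tilde\phi\,=\,\nabla\phi\circ d\pi+O(|\xi||\phi|).$$
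The map $d\pi$ differs from the orthogonal projection onto $T_yC$ by $O(\delta(\xi))$. The vectors $\dot f$ and $df_\xi e_i$ differ from $\zeta$ and $e_i$ by relative errors $O(\delta(\xi))$. This proves (a).

At $\xi=0$ we have $e_2=Je_1+O(h)$. Therefore
\begin{align*}
\la\zeta,P\phi\ra&=(\nabla_{e_2}\phi)(\zeta,e_1)-(\nabla_{e_1}\phi)(\zeta,e_2)+O(|\phi||\zeta|)\\
&=(\nabla_{e_2}\phi-I\nabla_{e_1}\phi)(\zeta,e_1)+O\big((h|\nabla\phi|+|\phi|)\,|\zeta|\big).
\end{align*}
By Section~\ref{S:forms}, the map $\phi\mapsto\phi(\cdot,e_1)|_N$ is an isometry up to $O(h)$. So $P$ is a Cauchy-Riemann operator up to the stated errors. For complex functions,
$$\la\partial_2u-i\partial_1u,\ \partial_2\phi-i\partial_1\phi\ra\,=\,\la du,d\phi\ra+{\rm Im}\,(du\wedge d\bar\phi)(e_1,e_2),$$
and the last term integrates to zero. This proves (b). Part (c) follows from (b) and a fixed partition of unity on $X$.
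\end{proof}

We now introduce norms. Let $|\cdot|_{0,1/2}$ and $|\cdot|_{1,1/2}$ be the H\"older norms in which sections are measured by $g$, while distances and derivatives are measured by $h^{-2}g$. In particular $\delta(\xi)\ls h^{-1}|\xi|_{1,1/2}$. For sections $\xi$ of $N$ and $G$ of $\Lambda|_C$, set
$$[\xi]\,=\,\sup_{y,r}\ \frac{\|\xi\|_{L^2(B(y,r))}}{r^{1+\gamma}},\qquad\quad
[G]_*\,=\,\sup_{y,r,\phi}\ \frac{\big|\int\la G,\phi\ra\,d\mu\big|}{r^{1+\gamma}\,\|\phi\|_1}.$$
Here $y\in C$, $h\le r\le 2\,{\rm diam}\,C$, and $\phi\neq0$ is supported in $B(y,r)$. Let $\cX=C^{1,1/2}(N)$ and $\cY=C^{0,1/2}(\Lambda|_C)$, with the norms
$$\|\xi\|_{\cX}=[\xi]+h^{1-\gamma}|\xi|_{1,1/2},\qquad\quad\|G\|_{\cY}=[G]_*+h^{2-\gamma}|G|_{0,1/2}.$$

\begin{lemma}\label{error}
$\|F(0)\|_{\cY}\ls h^2$.
\end{lemma}

\begin{proof}
Since $TC$ is within $O(h)$ of a complex line, with the derivative bounds of Section~\ref{S:Donaldson}, we have $|F(0)|_{0,1/2}\ls h$. So the H\"older part of the norm is $O(h^{3-\gamma})$.

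Let $\phi$ be supported in $B(y,r)$, where $r\geq h$. Write $\phi=\cE\phi+(\phi-\cE\phi)$ on $C$. Lemmas~\ref{periods}\,(b) and \ref{extension} give
$$\Big|\int\la F(0),\phi\ra\,d\mu\Big|\ \ls\ h^2\Big|\int_C\cE\phi\,\Big|+h\int_C|\phi-\cE\phi|\,d\mu\ \ls\ h^2\int_Xm_\phi.$$
The function $m_\phi$ is supported in a ball of $X$ of radius $O(r)$. So the last expression is $O(h^2r^2\|\phi\|_1)$ by the Cauchy-Schwarz inequality. Hence $[F(0)]_*\ls h^2$.
\end{proof}

\begin{lemma}\label{quadratic}
Let $Q(\xi)=F(\xi)-F(0)-P^*\xi$. If $\|\xi\|_{\cX}$ and $\|\xi'\|_{\cX}$ are at most $ch^{2-\gamma}$, then
$$\|Q(\xi)-Q(\xi')\|_{\cY}\ \ls\ h^{\gamma-2}\big(\|\xi\|_{\cX}+\|\xi'\|_{\cX}\big)\,\|\xi-\xi'\|_{\cX}.$$
\end{lemma}

\begin{proof}
Put $\delta=h^{-1}(|\xi|_{1,1/2}+|\xi'|_{1,1/2})$, so that $\delta\le h^{\gamma-2}(\|\xi\|_{\cX}+\|\xi'\|_{\cX})$. The value $F(\xi)(y)$ is a smooth function of $y$, $\xi(y)/h$ and $\nabla\xi(y)$. All derivatives of this function are uniformly bounded when $C$ carries the metric $h^{-2}g$. Taylor's formula gives
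$$|Q(\xi)-Q(\xi')|_{0,1/2}\,\ls\,\delta\,h^{-1}|\xi-\xi'|_{1,1/2}.$$
Next, let $\xi_t=t\xi+(1-t)\xi'$. By (\ref{defP}),
$$\int\la Q(\xi)-Q(\xi'),\phi\ra\,d\mu\,=\,\int_0^1\!\!\int\la\xi-\xi',(P_{\xi_t}-P)\phi\ra\,d\mu\,dt.$$
Lemma~\ref{operator}\,(a) then gives $[Q(\xi)-Q(\xi')]_*\ls\delta\,[\xi-\xi']$. The two estimates together prove the lemma.
\end{proof}

\section{Linear Estimates}\label{S:linear}

This section shows that $P^*$ is uniformly surjective modulo $\cH_J$.

\begin{prop}\label{inverse}
There is a linear map ${\mathcal R}:\cY\to\cX$ such that, for all $G\in\cY$,
$$G-P^*{\mathcal R}G\,\in\,\cH_J|_C\qquad\mbox{and}\qquad\|{\mathcal R}G\|_{\cX}\,\ls\,\|G\|_{\cY}.$$
\end{prop}

We obtain an $L^2$ estimate, improve it to a Morrey estimate, and then pass to H\"older norms. Let $\Pi$ be the orthogonal projection onto $\cH_J|_C$ in $L^2(\mu)$.

\step{1} We first prove
\begin{equation}\label{coercive}
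\|u\|_1\ \ls\ \|Pu\|+\|\Pi u\|.
\end{equation}
If this fails, there is a sequence of admissible sections with $k\to\infty$, and there are sections $u_k$ on their zero sets $C$, such that $\|u_k\|_1=1$ and $\|Pu_k\|+\|\Pi u_k\|\to0$. By Lemma~\ref{operator}\,(c), $\|u_k\|$ is bounded away from zero. The forms $\cE u_k$ are bounded in $W^{1,2}(X)$, so a subsequence converges in $L^2(X)$ to a section $\Phi$ of $\Lambda$. By (\ref{trace}), every smooth section $\Psi$ of $\Lambda$ satisfies
\begin{equation}\label{limsup}
\limsup_{k\to\infty}\,\|u_k-\Psi|_C\|\ \ls\ \|\Phi-\Psi\|_{L^2(X)}.
\end{equation}

We claim that $\Phi$ is closed. Let $Y$ be a vector field on $X$, with normal component $Y^\perp$ along $C$. Cartan's formula gives
$$h^2\int_C{\mathcal L}_Y\tilde u_k\,=\,h^2\int_C\iota_Yd\tilde u_k\,=\,\int\la Y^\perp,Pu_k\ra\,d\mu\ \longrightarrow\ 0.$$
Along $C$, the anti-invariant part of ${\mathcal L}_Y\tilde u_k$ is bounded by a multiple of $|\nabla u_k|+|u_k|$. Restricting it to $TC$ gains a factor $O(h)$. Hence $h^2\int_CR_Yu_k\to0$ as well. On the other hand, for smooth $\Psi$, Lemmas~\ref{periods}\,(a) and \ref{algebra}\,(b) give
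$$h^2\int_CR_Y\Psi\ \longrightarrow\ -\int_Xd(\iota_Y\omega)\wedge\Psi.$$
Since $R_Y$ is a bundle map, (\ref{limsup}) shows that this limit is bounded by a multiple of $\|\Phi-\Psi\|_{L^2(X)}$. Letting $\Psi\to\Phi$ gives $\int d(\iota_Y\omega)\wedge\Phi=0$. Every 1-form can be written as $\iota_Y\omega$, so the claim follows.

The form $\Phi$ is closed and self-dual, so it is harmonic and smooth. Thus $\Phi\in\cH_J$. Taking $\Psi=\Phi$ in (\ref{limsup}) gives
$$\|u_k\|\,\le\,\|\Pi u_k\|+\|u_k-\Pi u_k\|\,\le\,\|\Pi u_k\|+\|u_k-\Phi|_C\|\ \longrightarrow\ 0.$$
This contradiction proves (\ref{coercive}).

\step{2} Let $G\in\cY$. By (\ref{coercive}) there is a unique $u\in W^{1,2}$ with
\begin{equation}\label{weak}
\int\big(\la Pu,P\phi\ra+\la\Pi u,\phi\ra\big)\,d\mu\,=\,\int\la G,\phi\ra\,d\mu\qquad\mbox{for all }\phi,
\end{equation}
and $\|u\|_1\ls[G]_*$. Write $\Pi u=v|_C$ with $v\in\cH_J$. By (\ref{Hnorm}), $\|v\|_{C^1}\ls[G]_*$. We show that
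\begin{equation}\label{morrey}
[Pu]\ \ls\ [G]_*
\end{equation}
by Campanato's comparison method (cf.\ \cite{Gi}).

Fix $y\in C$ and a frame near $y$. Write $B_r=B(y,r)$. For a constant $M\geq1$ to be chosen, set
$$\Theta(r)\,=\,\int_{B_r}\big(|du|^2+M|u|^2\big)\,d\mu.$$
In the next four displays the implied constants do not depend on $M$ or $\theta$. Let $r$ be small and let $h\le\theta r\le r/4$. Choose $w\in W^{1,2}_0(B_r)$ so that $u-w$ is harmonic on $B_r$. Then $\|dw\|^2=\int\la du,dw\ra\,d\mu$, and $\|w\|\ls r\|dw\|$ by Lemma~\ref{harmonic}\,(b). Take $\phi=w$ in (\ref{weak}) and use Lemma~\ref{operator}\,(b). Since $h\le r$ and $\|v\|_{L^2(B_r)}\ls r^2[G]_*$, we obtain
$$\|dw\|^2\ \ls\ (r^2+M^{-1})\,\Theta(r)+r^{2+2\gamma}[G]_*^2.$$
Lemma~\ref{harmonic}\,(c), applied to $u-w$, gives
$$\int_{B_{\theta r}}|du|^2\,d\mu\ \ls\ \theta^{\,2+2\gamma_0}\,\Theta(r)+\|dw\|^2.$$
Lemma~\ref{harmonic}\,(a) and (\ref{volume}) give
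$$M\int_{B_{\theta r}}|u|^2\,d\mu\ \ls\ (\theta^4+Mr^2)\,\Theta(r).$$
Together these yield
$$\Theta(\theta r)\ \ls\ \big(\theta^{\,2+2\gamma_0}+M^{-1}+Mr^2\big)\,\Theta(r)+r^{2+2\gamma}[G]_*^2.$$
Since $\gamma<\gamma_0$, we can choose first $\theta$, then $M$, and then $r_0>0$, all independent of $k$, so that
$$\Theta(\theta r)\ \le\ \tfrac12\,\theta^{\,2+2\gamma}\,\Theta(r)+O\big(r^{2+2\gamma}[G]_*^2\big)\qquad(h/\theta\le r\le r_0).$$
Iterating from $\Theta(r_0)\ls[G]_*^2$ gives $\Theta(r)\ls r^{2+2\gamma}[G]_*^2$ for $h\le r\le r_0$. Larger radii are covered by the bound on $\|u\|_1$. Since $|Pu|\ls|\nabla u|+|u|$, this proves (\ref{morrey}).

\step{3} Set ${\mathcal R}G=\xi=Pu$. Equation (\ref{weak}) says that $P^*\xi=G-v|_C$. In the metric $h^{-2}g$, the first order operator $hP^*$ is uniformly elliptic and its coefficients are uniformly smooth. The interior Schauder estimate on balls of radius $h$ gives
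$$|\xi|_{1,1/2}\ \ls\ h\,|G-v|_{0,1/2}+\sup_y\,h^{-2}\|\xi\|_{L^2(B(y,h))}\ \ls\ h^{\gamma-1}\|G\|_{\cY},$$
where the last step uses (\ref{morrey}). This and (\ref{morrey}) prove Proposition~\ref{inverse}.\qed

\section{Image Localization and Existence of Curves}\label{S:A}

\noindent{\bf Proof of Theorem A :} If (b) holds, then (a) follows from (\ref{necessary}) and the equality $e\cdot[\alpha]=0$. Assume (a). By Theorem~\ref{DA}, we can choose an admissible section $s$ for each large $k$.

\step{1} We solve the equation modulo $\cH_J$. Consider the map
$$\xi\ \longmapsto\ -{\mathcal R}\big(F(0)+Q(\xi)\big).$$
By Lemma~\ref{error} and Proposition~\ref{inverse}, it sends $0$ to an element of norm at most $c_1h^2$, where $c_1\ls1$. By Lemma~\ref{quadratic}, its Lipschitz constant on the ball $\|\xi\|_{\cX}\le2c_1h^2$ is $O(h^\gamma)$. For large $k$ it is therefore a contraction of this ball. Its fixed point satisfies
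\begin{equation}\label{perturbed}
F(\xi)\,=\,v|_C\ \ \mbox{for some }v\in\cH_J,\qquad\quad|\xi|_{1,1/2}\,\ls\, h^{1+\gamma}.
\end{equation}
So $C'=f_\xi(C)$ is a connected embedded surface dual to $A+ke$.

\step{2} The first equation in (\ref{perturbed}) says that the tangent planes of $C'$ are tilted in the direction of $v$, like those of a $J_v$-holomorphic curve. We now apply the image localization argument (cf.\ \cite[Lemma 2.1]{L2}).

For $y\in C$, let $v'(y)\in\Lambda_y$ be the parallel transport of $v(f_\xi(y))$ back along the normal geodesic. By (\ref{Hnorm}), $|v'-v|\ls h\,\|v|_C\|$ on $C$. Since $v$ is closed, condition (a) and (\ref{defF}) give
$$0\,=\,h^2(A+ke)\cdot[v]\,=\,h^2\int_Cf_\xi^*v\,=\,\int\la F(\xi),v'\ra\,d\mu\,=\,\big(1+O(h)\big)\,\|v|_C\|^2.$$
Hence $v=0$ and $F(\xi)=0$. Thus $C'$ is $J$-holomorphic, and it is smooth by elliptic regularity. It is a graph over $C$ with $|\xi|=o(h)$ and $|\nabla\xi|=o(1)$. So $\frac1k[C']\to\omega$ by Lemma~\ref{periods}\,(a).

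\step{3} It remains to impose the point conditions. We may assume the $x_i$ are distinct. Choose disjoint Darboux charts centered at them. For $w=(w_i)\in(\R^4)^m$ with $|w|=O(h)$, cut off linear Hamiltonians at a fixed scale to obtain a Hamiltonian diffeomorphism $\psi_w$ that is translation by $w_i$ near $x_i$. It differs from the identity by $O(h)$ in every $C^j$ norm.

Lift $\psi_w$ to a connection preserving automorphism of $L$, and lift it to $L_A$ by parallel transport along the isotopy. The resulting sections $s_w=(\psi_w)_*s$ are admissible with uniform constants, because the change in $J$ contributes only $O(h|\nabla s|)=O(1)$ to $\del s_w$, and similarly for derivatives. Steps 1 and 2 turn $\psi_w(C)$ into a $J$-holomorphic curve $C'_w$. The maps $F$ and ${\mathcal R}$ vary continuously with $w$ and the contraction is uniform. So $C'_w$ varies continuously in the $C^1$ topology.

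By Proposition~\ref{bilip}, there is a point $y_i\in C$ within $O(h)$ of the origin $x_i$ of the $i$-th chart. Let $V_i\subset\R^4$ be the plane through the origin orthogonal to $T_{y_i}C$. Take $w_i=q_i-y_i$, where $q_i\in V_i$ and $|q_i|\le ch$. Then $\psi_w(C)$ meets $V_i$ orthogonally at $q_i$. So $C'_w$ meets $V_i$ at a unique nearby point $q_i+\epsilon_i(q)$, where $\epsilon_i$ is continuous and $|\epsilon_i|=o(h)$. By Brouwer's theorem there is a $q=(q_i)$ with $q_i=-\epsilon_i(q)$ for all $i$. The corresponding curve passes through all the $x_i$.\qed

\begin{remark}
Compatibility is used in an essential way in Lemma~\ref{periods}\,(b). If $\omega$ only tames $J$, the term $k\int\omega\wedge\Phi$ in (\ref{PL}) survives. Dimension four is what makes $N$ and $\Lambda$ have the same rank, so that the equation $F(\xi)=0$ is not overdetermined.
\end{remark}

\noindent{\bf Proof of the Corollary :} Let $\omega$ be any $J$-compatible symplectic form. By \cite{DLZ}, on a closed almost complex 4-manifold the classes orthogonal to $\cH_J$ are exactly those represented by closed invariant forms. By hypothesis they form a rational subspace of $H^2(X;\R)$, and it contains $[\omega]$. Fix closed invariant forms representing a basis of this subspace. Adding small multiples of them to $\omega$ gives $J$-compatible symplectic forms with rational classes, arbitrarily close to $\omega$. Apply Theorem~A to integral multiples of these forms.\qed

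\section{Curves of Bounded Area}\label{S:B}

In this last section, $(X,\omega,g)$ is a K\"ahler surface with complex structure $J_0$ and $p_g>0$. We cut off Lee's perturbation by a bump function, as in \cite{L2}. We then correct it so that it becomes compatible with a form cohomologous to $\omega$.

\medskip
\noindent{\bf Proof of Theorem B :} Choose $\alpha\in\cH_{J_0}$ and a point $x$ with $\alpha(x)\neq0$. For small $r$, let $\beta$ be a function with $0\le\beta\le1$ that equals $1$ on $B_X(x,r/2)$ and is supported in $B_X(x,r)$. Let $\sigma$ be the $L^2$ projection of $\beta\alpha$ onto $\cH_{J_0}$. Then $\sup|\sigma|\le c_2r^4$ with $c_2$ independent of $r$.

The anti-invariant form $\tau=\beta\alpha-\sigma$ is orthogonal to the space $\R\omega\oplus\cH_{J_0}$ of self-dual harmonic forms. By Hodge theory, it is the self-dual part of an exact form $d\rho$. Set $\omega_t=\omega+t\,d\rho$, and let $J_t$ be the $g$-orthogonal almost complex structure with fundamental form
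$$\frac{\omega+t\tau}{\sqrt{1+t^2|\tau|^2}}.$$
The self-dual part of $\omega_t$ is a positive multiple of this form, and anti-self-dual forms are $J_t$-invariant. So $J_t$ is compatible with $\omega_t$ for small $t>0$.

Suppose a non-constant $J_t$-holomorphic curve $C$ with $\omega_t$-area at most $R$ passes through $x$. For small $t$ its $g$-area is at most $2R$, and
\begin{equation}\label{last}
\int_C\alpha\,=\,t\int_C\frac{\beta|\alpha|^2-\la\alpha,\sigma\ra}{\sqrt{1+t^2|\tau|^2}}\,dA.
\end{equation}
The right side is $O(t)$. Cycles of area at most $2R$ represent only finitely many classes in $H_2(X;\R)$. Hence the left side is zero once $t$ is small, uniformly in $C$.

By the monotonicity lemma, the area of $C$ in $B_X(x,r/2)$ is at least $c_3r^2$. The constant $c_3>0$ is independent of $r$, provided $t$ is small in terms of $r$. So the integral on the right of (\ref{last}) is at least $c_4r^2-c_5Rr^4$, where $c_4,c_5>0$ do not depend on $r$ or $t$. Choosing first $r$ and then $t$ small gives a contradiction.

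Finally, Moser's theorem gives a diffeomorphism $\psi$ with $\psi^*\omega_t=\omega$. The structure $\psi^*J_t$ and the point $\psi^{-1}(x)$ have the required property.\qed

\end{document}
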